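\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}

\def\rmlabel{\upshape({\itshape\roman*\,})}
\def\alabel{\upshape({\itshape\alph*\,})}
\let\eps=\varepsilon
\let\rho=\varrho
\let\phi=\varphi
\let\lra=\longrightarrow
\let\vn=\varnothing
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ex}{ex}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\FF}{\mathbb{F}}
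\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Small Ramsey graphs of prescribed girth]{Small Ramsey graphs of prescribed girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the girth Ramsey theorem of Reiher and R\"odl, every graph~$F$ containing a cycle
has, for every number of colours~$r$, a Ramsey graph of the same girth as~$F$. The known
proofs give bounds of tower type or worse on its order. We show that polynomially many
vertices in~$r$ suffice if and only if~$F$ is bipartite. More strongly, for every
bipartite~$F$ we construct a graph of the same girth on at most~$\eps^{-C}$ vertices in
which any $\eps$-proportion of the edges contains an induced copy of~$F$. These graphs
are induced subgraphs of coset graphs of finite matrix groups of bounded dimension.
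\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Once a global property of graphs is known to be compatible with local sparseness, it is
natural to ask how many vertices are needed to have both. For the chromatic number the
answer came together with the existence theorem: the argument of Erd\H os~\cite{Er59}
produces graphs of girth at least~$g$ and chromatic number greater than~$r$ on $r^{O(g)}$
vertices. For edge colourings even the existence theorem is recent, and the graphs it
provides are enormous. In this article we determine for which target graphs a polynomial
bound like that of Erd\H os holds for edge colourings.

\subsection{Girth Ramsey theorem}\label{sec:grt}
For graphs $F$, $G$ and an integer $r\ge2$, the relation $G\lra(F)_r$ means that however
the edges of~$G$ are coloured with~$r$ colours, some induced copy of~$F$ is monochromatic.
The \emph{girth} of a graph is the length of its shortest cycle, and forests have infinite
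girth. The following theorem is due to Reiher and R\"odl~\cite{RR}.

\begin{thm}[Girth Ramsey theorem]\label{thm:grt}
For every graph~$F$ containing a cycle and every $r\ge2$ there is a graph~$G$ with
$G\lra(F)_r$ and $\girth(G)=\girth(F)$. \qed
\end{thm}

Earlier, Ne\v set\v ril and R\"odl~\cite{NR87} had shown how to avoid cycles of length at
most four, and R\"odl and Ruci\'nski~\cite{RRu} had settled the case that~$F$ is a cycle,
answering a question of Erd\H os~\cite{Er75}. Even cycles are the harder ones to avoid,
and the proof in~\cite{NR87} proceeds by a reduction to bipartite graphs~$F$
(see~\cite[\S1 and~\S2]{RR}). In its full strength the work of Reiher and R\"odl yields
Ramsey graphs that are locally contained in forests of copies of~$F$, and Reiher, R\"odl,
and Schacht~\cite{RRS} investigated which of these forests are unavoidable. Very recently,
Hubi\v cka and Ne\v set\v ril~\cite{HN} found a short proof of Theorem~\ref{thm:grt} along
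with a density version. For bipartite~$F$ and $\eps>0$ their result gives a graph of the
same girth in which any $\eps$-proportion of the edges contains a copy of~$F$.

Let $R^\star(F;r)$ be the least order of a graph~$G$ as in Theorem~\ref{thm:grt}. The
constructions in~\cite{RR} and~\cite{HN} iterate steps that can enlarge the graph
exponentially or more, and the number of steps grows with~$r$. For cycles, H\`an, Retter,
R\"odl, and Schacht~\cite{HRRS} obtained Ramsey graphs of the same girth whose order is
polynomial in the ordinary Ramsey number, and hence polynomial in~$r$ for even cycles.
They use random graphs near the threshold for the Ramsey property, an approach limited to
very sparse graphs~$F$. If~$F$ has minimum degree at least three, then at this threshold a
typical edge already lies in many cycles of length four, however large the girth of~$F$
may be. We are not aware of an earlier polynomial bound even for general bipartite graphs
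of girth six.

\subsection{New results}\label{sec:new}
Our main result is the density version of the girth Ramsey theorem for all bipartite
graphs with a polynomial bound.

\begin{thm}\label{thm:main}
For every bipartite graph~$F$ and every integer $g\le\girth(F)$ there is a constant~$C$
such that for every $\eps\in(0,1/2]$ there is a bipartite graph~$G$ with at least one edge
and the following properties.
\begin{enumerate}[label=\alabel]
\item\label{it:size} We have $|V(G)|\le\eps^{-C}$.
\item\label{it:dense} Every set of at least $\eps|E(G)|$ edges of~$G$ contains the edge
set of an induced subgraph of~$G$ isomorphic to~$F$.
\item\label{it:girth} We have $\girth(G)\ge g$.
\end{enumerate}
\end{thm}

The proof is completed in \S\ref{sec:coset} and does not rely on Theorem~\ref{thm:grt}.
Together with two simple lower bounds, Theorem~\ref{thm:main} shows that $R^\star(F;r)$
grows polynomially in~$r$ exactly when~$F$ is bipartite.

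\begin{thm}\label{thm:dichotomy}
Let~$F$ be a graph containing a cycle.
\begin{enumerate}[label=\alabel]
\item If~$F$ is bipartite, then there is a constant~$C$ such that for all $r\ge2$ we have
\[
r^{\girth(F)/2-1}\le R^\star(F;r)\le r^C\,.
\]
\item If~$F$ is not bipartite, then $R^\star(F;r)>2^r$ for all $r\ge2$.
\end{enumerate}
\end{thm}

Thus for bipartite graphs preserving the girth costs only a polynomial in the ordinary
Ramsey number. We do not know whether the same is true for all graphs. Our exponent~$C$ is
very large in terms of~$F$, and our graphs are not locally forests of copies in the sense
of~\cite{RR,RRS}, since distinct copies of~$F$ may share entire stars.

\subsection{Large free subgraphs}
Write $\ex(G,F)$ for the maximum number of edges in an $F$-free subgraph of~$G$. For
sufficiently connected~$F$ it is shown in~\cite[Theorem~1.6]{RRS} that there are Ramsey
graphs~$G$ of the same girth as~$F$ for which $\ex(G,F)$ is almost
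$(1-1/|E(F)|)|E(G)|$. Applying Theorem~\ref{thm:main} with $\eps=n^{-1/C}$ and adding
isolated vertices, we obtain graphs at the opposite extreme.

\begin{cor}\label{cor:turan}
For every bipartite graph~$F$ containing a cycle there is $c>0$ such that for all
large~$n$ some graph~$G$ on~$n$ vertices satisfies $\girth(G)=\girth(F)$ and
$\ex(G,F)\le n^{-c}|E(G)|$. \qed
\end{cor}

\subsection{The construction}
Let $X$ and~$Y$ be the vertex classes of~$F$. We take a finite group~$\bA$ generated by
subgroups $\bA_x$ with $x\in X$ and a finite group~$\bB$ generated by subgroups $\bB_y$
with $y\in Y$. We embed both into a finite group~$\Gamma$ in which~$\bA_x$ commutes
with~$\bB_y$ exactly when~$xy$ is an edge of~$F$. In the intersection graph of the cosets
of~$\bA$ and~$\bB$, any $c\in\Gamma$ and any nontrivial elements $a_x\in\bA_x$ and
$b_y\in\bB_y$ give a copy
\[
x\longmapsto ca_x\bB\,,\qquad y\longmapsto cb_y\bA
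\]
of~$F$. This graph has many short cycles. We show that each of them has two consecutive
edges differing by an element of a single group~$\bA_x$ or~$\bB_y$. All such pairs
disappear when the vertices are restricted according to two sparse sets $A\subseteq\bA$
and $B\subseteq\bB$, and these sets can be chosen so that the density property survives.

The groups are constructed in \S\ref{sec:groups} as matrix groups of bounded dimension,
which is the source of the polynomial bound. Their short relations are analysed
in~\S\ref{sec:relations}, and the sparse sets are found in~\S\ref{sec:corners}.

Several ingredients have precedents. Finite groups without short cycles of cosets were
used by Otto~\cite{Otto} to construct hypergraph covers, and finite quotients of graph
products of cyclic groups control the short cycles in~\cite{HN}. Splitting a graph product
as an amalgam over a retract is a standard device (see~\cite{Green,HW}), and the
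representation in \S\ref{sec:groups} is modelled on the Magnus embedding~\cite{Magnus}. The
use of Euler's formula in \S\ref{sec:relations} comes from small cancellation
theory~\cite{LS}, and \S\ref{sec:corners} is an application of the container
method~\cite{BMS,ST} similar to those in~\cite{HRRS}.

\section{Groups with retractions}\label{sec:groups}

In this section we show how to remove unwanted short relations from a matrix group over a
finite field, while keeping the dimension bounded independently of the field.

\begin{dfn}[$V$-groups]\label{dfn:Vgroup}
Let~$V$ be a finite set. A \emph{$V$-group} is a group~$\Gamma$ together with
subgroups~$(\Gamma_v)_{v\in V}$ generating it, such that for every $U\subseteq V$ there is
an endomorphism~$\rho_U$ of~$\Gamma$ which fixes~$\Gamma_v$ pointwise for $v\in U$ and is
trivial on~$\Gamma_v$ for $v\notin U$.
\end{dfn}

We write $\Gamma_U$ for the subgroup generated by all~$\Gamma_v$ with $v\in U$. It is a
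$U$-group, and it is both the image and the set of fixed points of~$\rho_U$. Since
$\rho_U\rho_W=\rho_{U\cap W}$, we have
\begin{equation}\label{eq:cap}
\Gamma_U\cap\Gamma_W=\Gamma_{U\cap W}
\end{equation}
for all $U,W\subseteq V$. We call a group \emph{$(q,d)$-linear} if it is isomorphic to a
subgroup of~$\GL_d(\FF_q)$. Such a group has at most~$q^{d^2}$ elements.

Now let~$H$ be a graph on~$V$. We denote by~$\Gamma^H$ the free product of the
groups~$\Gamma_v$ modulo all relations that hold in~$\Gamma_U$ for some clique~$U$ of~$H$.
The natural map $\Gamma^H\lra\Gamma$ shows that the groups~$\Gamma_U$ for cliques~$U$ embed
into~$\Gamma^H$, and we regard them as subgroups. Each of them is mapped into itself by
every~$\rho_W$. Consequently~$\Gamma^H$ is again a $V$-group, and its retraction~$\rho_W$
shows that
\begin{equation}\label{eq:restrict}
(\Gamma^H)_W=(\Gamma_W)^{H[W]}\,.
\end{equation}
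In particular, if~$u$ and~$w$ are distinct and not adjacent, then $(\Gamma^H)_{\{u,w\}}$ is
the free product $\Gamma_u*\Gamma_w$. The \emph{length} of an element of~$\Gamma^H$ is the
least number of factors needed to write it as a product of elements of groups~$\Gamma_U$
for cliques~$U$. The retractions do not increase lengths, so the length of an element of
the group~\eqref{eq:restrict} is the same there as in~$\Gamma^H$.

\begin{dfn}[Unfoldings]\label{dfn:unfold}
For an integer $L\ge1$, an \emph{$(H,L)$-unfolding} of~$\Gamma$ is a quotient
of~$\Gamma^H$ which is a $V$-group with respect to the images of the groups~$\Gamma_v$, and
whose kernel contains no nontrivial element of length at most~$L$.
\end{dfn}

Note that for every clique~$U$ the group~$\Gamma_U$ embeds into every unfolding.

\begin{prop}\label{prop:unfold}
For all $n,d,L\ge1$ there is an integer~$d'$ such that the following holds for every prime
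power~$q$. If $|V|\le n$ and~$H$ is a graph on~$V$, then every $(q,d)$-linear $V$-group has
a $(q,d')$-linear $(H,L)$-unfolding.
\end{prop}

\begin{proof}
We argue by induction on~$n$, for all~$d$ and~$L$ simultaneously, and call a number
\emph{bounded} if it is bounded in terms of $n$, $d$, and~$L$. Let~$\Gamma$ be the given
group and set $\Delta=\Gamma^H$. It suffices to find a representation~$\vartheta$
of~$\Delta$ over~$\FF_q$ of bounded dimension whose kernel contains no nontrivial element
of length at most~$L$. Indeed, the kernel of
$\bigoplus_{U\subseteq V}\vartheta\circ\rho_U$ is contained in that of~$\vartheta$ and is
mapped into itself by every~$\rho_W$, so the image of this representation is as required.

If~$H$ is complete, then $\Delta=\Gamma$ and we are done. Otherwise choose distinct
non-adjacent vertices~$u$, $w$ and set
\[
V_1=V\smallsetminus\{u\}\,,\qquad V_2=V\smallsetminus\{w\}\,,\qquad V_0=V_1\cap V_2\,,
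\]
as well as $\Delta_i=\Delta_{V_i}$. Every clique lies in~$V_1$ or in~$V_2$. Hence two
homomorphisms from~$\Delta_1$ and~$\Delta_2$ into the same group that agree on~$\Delta_0$
have a common extension to~$\Delta$. For $i\in\{1,2\}$ let~$K_i$ be the kernel
of~$\rho_{V_0}$ on~$\Delta_i$, so that $\Delta_i=K_i\rtimes\Delta_0$.

By~\eqref{eq:restrict} we can apply the induction hypothesis to~$V_1$ and~$V_2$,
with~$2L^2$ in place of~$L$. Composing the two resulting representations with~$\rho_{V_1}$
and~$\rho_{V_2}$ and taking their direct sum, we obtain a homomorphism
$\phi\colon\Delta\lra\GL_m(\FF_q)$ with bounded~$m$ such that
\begin{equation}\label{eq:phi}
\phi(\gamma)\ne I\quad\text{for all nontrivial $\gamma\in\Delta_1\cup\Delta_2$ of length
at most $2L^2$.}
\end{equation}

Let $M_1$ and~$M_2$ be two copies of the algebra of $m\times m$ matrices over~$\FF_q$, and
write~$[Z]_i$ for the copy of a matrix~$Z$ in~$M_i$. Consider the space
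\[
T=\FF_q\oplus\bigoplus_{\ell=1}^{L}\ \bigoplus_{(i_1,\dots,i_\ell)}
M_{i_1}\otimes\dots\otimes M_{i_\ell}\,,
\]
where $(i_1,\dots,i_\ell)$ ranges over the two alternating sequences in~$\{1,2\}^\ell$. We
multiply tensors by concatenation. If the two factors that become adjacent belong to the
same algebra, they are replaced by their product, and if more than~$L$ factors remain, the
result is zero. In other words, $T$ is the free product of~$M_1$ and~$M_2$ with a new
identity~$1$ adjoined, modulo the ideal spanned by the tensors with more than~$L$ factors.
It is an associative algebra of bounded dimension.

For $k\in K_i$ put $t_i(k)=1+[\phi(k)-I]_i$, and for $c\in\Delta_0$ let~$\sigma_c$ be the
automorphism of~$T$ that conjugates every tensor factor by~$\phi(c)$. Then
\[
t_i(kk')=t_i(k)t_i(k')\qquad\text{and}\qquad\sigma_c(t_i(k))=t_i(ckc^{-1})\,.
\]
So we obtain a linear action of~$\Delta_i$ on~$T$ by letting~$kc$ act as
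$z\longmapsto t_i(k)\sigma_c(z)$. The two actions agree on~$\Delta_0$ and therefore extend
to a representation~$\psi$ of~$\Delta$ on~$T$. We show that $\vartheta=\phi\oplus\psi$ has
the desired property.

Let $\gamma=\gamma_1\cdots\gamma_L\ne1$, where each factor lies in~$\Gamma_U$ for some
clique~$U$. With $c_s=\rho_{V_0}(\gamma_1\cdots\gamma_s)$ and $c_0=1$ we have
\[
\gamma=(c_0\gamma_1c_1^{-1})(c_1\gamma_2c_2^{-1})\cdots(c_{L-1}\gamma_Lc_L^{-1})\,c_L\,.
\]
Each of the~$L$ brackets lies in $K_1\cup K_2$ and has length at most~$2L$. By repeatedly
deleting trivial brackets and merging adjacent brackets from the same group~$K_i$, we reach
an expression $\gamma=k_1\cdots k_\ell c_L$ with $\ell\le L$, in which the indices
$i_1,\dots,i_\ell$ alternate and each $k_s\in K_{i_s}$ is nontrivial and of length at
most~$2L^2$. If $\ell=0$, then $\gamma\in\Delta_0$ and~\eqref{eq:phi} gives
$\phi(\gamma)\ne I$. If $\ell\ge1$, then~$\psi(\gamma)$ sends $1\in T$ to
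$t_{i_1}(k_1)\cdots t_{i_\ell}(k_\ell)$. The component of this element with~$\ell$ tensor
factors is
\[
[\phi(k_1)-I]_{i_1}\otimes\dots\otimes[\phi(k_\ell)-I]_{i_\ell}\,,
\]
which is nonzero by~\eqref{eq:phi}. Hence~$\psi(\gamma)$ is not the identity.
\end{proof}

\section{Short relations in systems of groups}\label{sec:relations}

A short cycle in our graph will give a short relation between elements of overlapping
copies of one finite group. Here we develop a criterion that excludes such relations.
In~\S\ref{sec:loose} we state it and construct the groups to which it applies, and
in~\S\ref{sec:pictures} we prove it.

\subsection{Loose systems}\label{sec:loose}
Let~$\cP$ be a family of subsets of a finite set~$\Omega$ that is closed under
intersections and contains all sets with at most one element. We call the elements
of~$\Omega$ \emph{letters} and the members of~$\cP$ \emph{flats}. A \emph{system of groups}
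on~$\cP$ consists of groups~$(\Lambda_P)_{P\in\cP}$ with $\Lambda_\vn=\{1\}$ and compatible
inclusions $\Lambda_Q\le\Lambda_P$ for $Q\subseteq P$. Its \emph{colimit} is the free
product of all groups~$\Lambda_P$ modulo the identifications given by these inclusions. The
colimit over a subfamily of~$\cP$ is defined in the same way.

\begin{dfn}[Loose systems]\label{dfn:loose}
A system of groups is \emph{$L$-loose} if the following holds.
\begin{enumerate}[label=\rmlabel]
\item\label{it:embed} Every group~$\Lambda_P$ embeds into the colimit.
\item\label{it:loose} Let $m\le L$, let $Q_1,\dots,Q_m\subsetneq P$ be flats, and let
$w_s\in\Lambda_{Q_s}$ for $s\in[m]$. If the equation $w_1\cdots w_m=1$ holds
in~$\Lambda_P$, then it holds in the colimit over the flats properly contained in~$P$.
\end{enumerate}
\end{dfn}

The \emph{incidence graph} of a family of flats is the bipartite graph joining each of its
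distinct members to the letters it contains.

\begin{prop}\label{prop:forest}
Let $P_1,\dots,P_j$ be flats of an $L$-loose system, where $2\le j\le L/4$. Suppose that
$P_i\ne P_{i+1}$ for all $i<j$ and that the incidence graph of $\{P_1,\dots,P_j\}$ is a
forest. If elements $u_i\in\Lambda_{P_i}$ satisfy $u_1\cdots u_j=1$ in the colimit, then
for some~$i$ there is a flat $Q\subseteq P_i$ with $|Q|\le1$ and $u_i\in\Lambda_Q$.
\end{prop}

For a bipartite graph~$F$ with vertex classes~$X$ and~$Y$, let~$\cU_X$ be the family
consisting of~$X$, the neighbourhoods~$N(y)$ with $y\in Y$, and the subsets of~$X$ with at
most one element. We define~$\cU_Y$ symmetrically. If~$F$ has no cycle of length four, then
both families are closed under intersections.

\begin{lemma}\label{lem:local}
Let~$F$ be a bipartite graph with classes~$X$, $Y$ and girth at least eight, such that
$|X|\ge2$ and $N(y)\ne X$ for all $y\in Y$. For every~$L$ there is an integer~$d$ with the
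following property. For every prime power~$q$ there is a $(q,d)$-linear $X$-group~$\bA$
such that $|\bA_x|=q$ for all $x\in X$ and the system $(\bA_U)_{U\in\cU_X}$ is $L$-loose.
\end{lemma}

\begin{proof}
Let~$H$ be the graph on~$X$ in which two vertices are adjacent if they have a common
neighbour in~$F$. Every flat other than~$X$ is a clique of~$H$. Conversely, if a clique
contains two neighbours~$x$, $x'$ of some $y\in Y$, then it is contained in~$N(y)$, as a
further vertex outside~$N(y)$ would lead to a cycle of length four or six in~$F$. So every
clique lies in a flat other than~$X$.

The additive group~$\FF_q^X$ is a $(q,2|X|)$-linear $X$-group. Using
Proposition~\ref{prop:unfold} twice, we first take an unfolding~$\Gamma$ of this group with
respect to the edgeless graph on~$X$ and~$L$, and then an $(H,L)$-unfolding~$\bA$
of~$\Gamma$. The dimension of~$\bA$ is bounded in terms of~$|X|$ and~$L$, and every~$\bA_x$
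has~$q$ elements.

As~$X$ is a flat, the colimit of the system is~$\bA$ itself, which
gives~\ref{it:embed}. Condition~\ref{it:loose} is trivial for $|P|\le1$. If $P=N(y)$ has at
least two elements, then the flats properly contained in~$P$ have at most one element, and
their colimit is the free product of the groups~$\bA_x$ with $x\in P$. Since
$\bA_P=\Gamma_P$, the condition follows from the choice of~$\Gamma$. Finally, for $P=X$ the
colimit over the proper subflats is~$\Gamma^H$ by the first paragraph, and the condition
follows from the choice of~$\bA$.
\end{proof}

\subsection{Pictures}\label{sec:pictures}
Fix a system of groups, flats $P_1,\dots,P_j$, and elements $u_i\in\Lambda_{P_i}$. A
\emph{picture} for $(u_1,\dots,u_j)$ is a finite multigraph, possibly with loops, drawn
without crossings in a closed disc. It meets the boundary circle exactly in~$j$ vertices
$b_1,\dots,b_j$, in clockwise order, and its other vertices are called \emph{inner}. It is
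labelled as follows.
\begin{itemize}
\item Every vertex~$v$ carries a flat~$P(v)$, and $P(b_i)=P_i$.
\item The two ends of an edge~$vw$ carry mutually inverse elements
of~$\Lambda_{P(v)\cap P(w)}$.
\item The product in~$\Lambda_{P(v)}$ of the labels at~$v$, read anticlockwise, is~$1$
if~$v$ is inner and~$u_i$ if $v=b_i$. In the latter case the reading starts and ends at
the boundary circle.
\end{itemize}

\begin{fact}\label{fact:vK}
We have $u_1\cdots u_j=1$ in the colimit if and only if there is a picture for
$(u_1,\dots,u_j)$. \qed
\end{fact}

This is van Kampen's lemma~\cite[Chapter~V.1]{LS} in planar dual form. It is applied to
the presentation of the colimit whose generators are the elements of the
groups~$\Lambda_P$ and whose relations are their multiplication tables and the
identifications. The regions of a van Kampen diagram become the inner vertices of the
picture.

\begin{proof}[Proof of Proposition~\ref{prop:forest}]
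For a picture let~$n_s$ be the number of inner vertices~$v$ with $|P(v)|=s$, and let~$e$ be
the number of edges. Choose a picture for $(u_1,\dots,u_j)$ that minimises
$(n_{|\Omega|},\dots,n_1,n_0,e)$ lexicographically. Then no edge has trivial labels and
every component contains a boundary vertex, since otherwise we could delete the edge or the
component. Moreover, no face is bounded by just two parallel edges, since these could be
merged by multiplying their labels.

Next, there are no loops. Indeed, a loop at~$v$ encloses only inner vertices. By
Fact~\ref{fact:vK} the product of the labels at~$v$ inside the loop is trivial in the
colimit, and by Definition~\ref{dfn:loose}\ref{it:embed} it is trivial in~$\Lambda_{P(v)}$.
As the two labels of the loop cancel, we could delete it together with everything it
encloses.

\begin{clm}\label{clm:inner}
There are no inner vertices.
\end{clm}

\begin{proof}
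Let~$v$ be an inner vertex. If some neighbour~$w$ satisfied $P(v)\subseteq P(w)$, then we
could contract an edge~$vw$ into~$w$. This would leave the product at~$w$ unchanged and
remove an inner vertex, contrary to minimality. So the labels $w_1,\dots,w_m$ at~$v$, read
anticlockwise, lie in groups $\Lambda_{Q_1},\dots,\Lambda_{Q_m}$, where each
$Q_s\subsetneq P(v)$ is the intersection of~$P(v)$ with the flat of a neighbour.

Suppose that $m\le L$. By Definition~\ref{dfn:loose}\ref{it:loose} and Fact~\ref{fact:vK}
there is a picture for $(w_m^{-1},\dots,w_1^{-1})$ with boundary flats $Q_m,\dots,Q_1$ in
which all flats are properly contained in~$P(v)$. Insert it in place of~$v$ and attach the
former edges at~$v$ to its boundary vertices, which thereby become inner vertices with
product~$1$. This decreases~$n_{|P(v)|}$ and leaves~$n_s$ unchanged for all larger~$s$,
again contrary to minimality. Hence every inner vertex has degree at least~$L+1$.

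Let~$n$ be the number of inner vertices. Adding the~$j$ arcs of the boundary circle, we
obtain a connected plane multigraph without loops that has $n+j$ vertices and $e+j$ edges.
By Euler's formula it has $e-n+1$ faces inside the disc. Their lengths sum to~$2e+j$. A
face of length two is incident with one of the arcs, so there are at most~$j$ such faces,
and all others have length at least three. Therefore $2e+j\ge3(e-n+1)-j$, and
\[
(L+1)n\le2e\le6n+4j-6\le6n+L-6\,.
\]
This yields $(L-5)n\le L-6$, whence $n=0$.
\end{proof}

Call an edge~$b_ib_k$ \emph{special} if $P_i=P_k$. As the incidence graph is a forest and
no label is trivial, for every other edge~$b_ib_k$ the set $P_i\cap P_k$ consists of
exactly one letter, which we call the letter of that edge. Assume that the conclusion of
the proposition fails. Then every vertex~$b_i$ that lies on no special edge lies on two
edges with different letters.

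Consider a walk along non-special edges in which consecutive edges have different letters.
Listing its flats and letters alternately gives a walk without backtracking in the
incidence forest. Consequently, no flat occurs twice along such a walk. If there were no
special edge, we could continue such a walk forever, which is absurd.

So let $b_ib_k$ be a special edge with $i<k$ and $k-i$ minimal. Since $P_i\ne P_{i+1}$, we
have $k\ge i+2$. By planarity, every edge at a vertex~$b_s$ with $i<s<k$ has its other end
in $\{b_i,\dots,b_k\}$, and by minimality it is not special. Starting at~$b_{i+1}$ with two
edges with different letters, we can therefore extend a walk of the above kind in both
directions until both ends lie in $\{b_i,b_k\}$. Along this walk the flat $P_i=P_k$ occurs
twice, a contradiction.
\end{proof}

\section{Sparse sets containing corners}\label{sec:corners}

Let $\bA_1,\dots,\bA_s$ be subgroups of a finite group~$\bA$. A \emph{corner} with
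\emph{centre} $c\in\bA$ is a set $\{ca_1,\dots,ca_s\}$ with
$a_i\in\bA_i\smallsetminus\{1\}$ for all $i\in[s]$. We call a set $A\subseteq\bA$
\emph{separated} if it meets every left coset of every~$\bA_i$ at most once.

\begin{prop}\label{prop:corners}
For every $s\ge2$ there is a constant~$C_0$ such that the following holds for all
$\eps\in(0,1/2]$ and $q\ge\eps^{-C_0}$. If the subgroups $\bA_1,\dots,\bA_s$ of a finite
group~$\bA$ have order~$q$ and pairwise trivial intersections, then there is a nonempty
separated set $A\subseteq\bA$ such that every subset of~$A$ with at least~$\eps|A|$
elements contains a corner.
\end{prop}

We use the following special case of the container theorem of Saxton and
Thomason~\cite[Corollary~3.6]{ST}. Here $\Delta_j(\cH)$ denotes the largest number of edges
of a hypergraph~$\cH$ containing a given set of~$j$ vertices.

\begin{thm}[Saxton and Thomason]\label{thm:ST}
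For every $s\ge2$ there is $K\ge2$ with the following property. Let~$\cH$ be an $s$-uniform
hypergraph with~$N$ vertices and average degree $D>0$, and let $\eta,\tau\in(0,1/K)$
satisfy $\Delta_j(\cH)\le\eta\tau^{j-1}D/K$ for $2\le j\le s$. Then there is a
family~$\cC$ of vertex sets with
\[
\log|\cC|\le K\log(1/\eta)\,\tau\log(1/\tau)\,N
\]
such that every independent set is contained in a member of~$\cC$ and every member of~$\cC$
spans at most $\eta|E(\cH)|$ edges. \qed
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:corners}]
Set $N=|\bA|\ge q^2$ and
\[
\delta=\frac{\eps}{20}\,,\qquad\eta=\frac{\delta^{s+1}}{2K(4s)^ss!}\,,\qquad
\tau=q^{-1-1/s}\,,\qquad p=\frac1{8sq}\,,\qquad m=pN\ge\frac q{8s}\,.
\]
Whenever we say below that~$q$ is large, a bound $q\ge\eps^{-C_0}$ with~$C_0$ depending
only on~$s$ suffices.

Let~$\cH$ be the $s$-uniform hypergraph of corners. For $i\ne k$ a left coset of~$\bA_i$
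meets a left coset of~$\bA_k$ at most once. So two points of a corner together with their
indices determine the centre. It follows that each corner arises from at most~$s!$ tuples
$(c,a_1,\dots,a_s)$ and that
\[
|E(\cH)|\le Nq^s\,,\qquad D\ge\frac{(q/2)^s}{s!}\,,\qquad
\Delta_j(\cH)\le s^sq^{s-j}\quad\text{for $2\le j\le s$.}
\]
As $\tau^{j-1}\ge q^{-j+1/s}$, we have
$\Delta_j(\cH)\le(2s)^ss!\,q^{-1/s}\tau^{j-1}D$. For large~$q$, Theorem~\ref{thm:ST}
therefore applies and yields a family~$\cC$ with
\begin{equation}\label{eq:containers}
\log|\cC|\le16Ks\log(1/\eta)\,q^{-1/s}(\log q)\,m\le\frac{\eps m}4\,.
\end{equation}

Every $T\in\cC$ has fewer than~$\delta N$ elements. To see this, suppose $|T|\ge\delta N$
and call a left coset of some~$\bA_i$ \emph{thin} if it contains fewer than
$\delta q/(2s)$ elements of~$T$. At most~$\delta N/2$ elements of~$T$ lie in thin cosets.
For each of the other elements $c\in T$ and each~$i$ there are at least $\delta q/(4s)$
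choices of $a_i\ne1$ with $ca_i\in T$, since~$q$ is large. Thus the number of corners
in~$T$ is at least
\[
\frac1{s!}\cdot\frac{\delta N}2\Big(\frac{\delta q}{4s}\Big)^s>\eta Nq^s
\ge\eta|E(\cH)|\,,
\]
which is impossible.

Now let~$R$ contain each element of~$\bA$ independently with probability~$p$. By
Chebyshev's inequality, $|R|<3m/4$ has probability at most $16/m\le1/8$. The expected
number of elements of~$R$ that share a left coset of some~$\bA_i$ with another element
of~$R$ is at most $Nsqp^2=m/8$, so with probability at least~$1/2$ there are at most~$m/4$
of them. Finally, with $t=\lceil\eps m/2\rceil$, each $T\in\cC$ satisfies
$|R\cap T|\ge t$ with probability at most
\[
\binom{|T|}tp^t\le\Big(\frac{\mathrm e\delta m}t\Big)^t\le\mathrm e^{-\eps m/2}\,.
\]
By~\eqref{eq:containers} the probability that this happens for some $T\in\cC$ is at most
$\mathrm e^{-\eps m/4}\le1/8$.

Fix an outcome avoiding these three bad events, and obtain~$A$ from~$R$ by deleting all
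elements that share a coset with another one. Then~$A$ is separated and $|A|\ge m/2$. A
subset of~$A$ with at least~$\eps|A|$ elements lies in no member of~$\cC$ and hence contains
a corner.
\end{proof}

\section{Ramsey graphs from cosets}\label{sec:coset}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:dichotomy}. We define the
graph~$G$ in~\S\ref{sec:graph}, verify its density property in~\S\ref{sec:density}, and
bound its girth in~\S\ref{sec:girth}.

Throughout, $F$ is a bipartite graph with classes~$X$ and~$Y$, and $g\le\girth(F)$. We may
assume $g\ge4$. After adding two isolated vertices to each class, we may also assume that
$|X|,|Y|\ge2$ and that no vertex is adjacent to the whole opposite class. All constants
depend only on~$F$ and~$g$.

\subsection{The graph}\label{sec:graph}
For every prime power~$q$ we define an $X$-group~$\bA(q)$ and a $Y$-group~$\bB(q)$. If
$g\le6$, we take the additive groups~$\FF_q^X$ and~$\FF_q^Y$. If $g\ge7$, then~$F$ has
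girth at least eight, and we take the groups provided by Lemma~\ref{lem:local} with $L=2g$
for the two classes of~$F$. In both cases the groups are $(q,d)$-linear for a constant~$d$.
Their distinguished subgroups have order~$q$ and, by~\eqref{eq:cap}, pairwise trivial
intersections. Let~$C_0$ be such that Proposition~\ref{prop:corners} holds for $s=|X|$ and
for $s=|Y|$.

Given $\eps\in(0,1/2]$, let~$q_1$ be the least power of two with $q_1\ge(2/\eps)^{C_0}$.
Set $\bB=\bB(q_1)$, and let $B\subseteq\bB$ be the separated set given by
Proposition~\ref{prop:corners} for the density~$\eps/2$. Next put
\[
\eps'=\frac{\eps}{2|\bB|}\,,
\]
and let~$q_2$ be the least power of~$q_1$ with $q_2\ge(1/\eps')^{C_0}$. Set $\bA=\bA(q_2)$,
and let $A\subseteq\bA$ be the separated set given by Proposition~\ref{prop:corners} for
the density~$\eps'$.

Since~$\FF_{q_1}$ is a subfield of~$\FF_{q_2}$, the direct product $\bA\times\bB$ is a
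$(q_2,2d)$-linear $(X\cup Y)$-group. Let~$F^+$ be obtained from~$F$ by turning both classes
into cliques, and set
\[
\widetilde\Gamma=(\bA\times\bB)^{F^+}\,.
\]
Explicitly, $\widetilde\Gamma$ is the free product of~$\bA$ and~$\bB$ modulo the relations
that~$\bA_x$ commutes with~$\bB_y$ for every edge~$xy$ of~$F$. By
Proposition~\ref{prop:unfold} there is a $(q_2,d')$-linear $(F^+,g)$-unfolding~$\Gamma$ of
$\bA\times\bB$, where~$d'$ is a constant. It contains $\bA=\Gamma_X$ and $\bB=\Gamma_Y$,
and these subgroups intersect trivially.

The retraction~$\rho_X$ is constant on every left coset of~$\bB$ and maps every left coset
of~$\bA$ bijectively onto~$\bA$. The symmetric statement holds for~$\rho_Y$. We let~$G$ be
the bipartite graph with vertex classes
\[
\{\gamma\bB\colon\gamma\in\Gamma\text{ and }\rho_X(\gamma)\in A\}
\qquad\text{and}\qquad
\{\gamma\bA\colon\gamma\in\Gamma\text{ and }\rho_Y(\gamma)\in B\}\,,
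\]
in which two cosets are adjacent if they intersect. Adjacent cosets have exactly one common
element, so we can identify the edge set of~$G$ with
\[
E=\{\gamma\in\Gamma\colon\rho_X(\gamma)\in A\text{ and }\rho_Y(\gamma)\in B\}\,.
\]
This set is nonempty, as it contains~$ab$ for all $a\in A$ and $b\in B$. Moreover,
\begin{equation}\label{eq:size}
q_1\le2\Big(\frac2\eps\Big)^{C_0},\qquad
q_2\le q_1\Big(\frac{2q_1^{d^2}}{\eps}\Big)^{C_0},\qquad\text{and}\qquad
|V(G)|\le|\Gamma|\le q_2^{(d')^2}\,.
\end{equation}

\subsection{Dense sets of edges}\label{sec:density}
A copy of~$F$ arises from one corner in~$\bB$ and one corner in~$\bA$.

\begin{lemma}\label{lem:density}
Every set $S\subseteq E$ with $|S|\ge\eps|E|$ contains the edge set of an induced copy
of~$F$ in~$G$.
\end{lemma}

\begin{proof}
Call the vertices of the form~$\gamma\bB$ \emph{left vertices}. The edges at a left vertex
are mapped bijectively onto~$B$ by~$\rho_Y$. Hence at least an $(\eps/2)$-proportion of the
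left vertices~$v$ lie on at least~$\eps|B|/2$ edges from~$S$, and for each of them
$\rho_Y(v\cap S)$ contains a corner. Some $\kappa\in\bB$ is the centre of such a corner for
at least an $\eps'$-proportion of all left vertices. As~$B$ is separated, it contains only
one corner with centre~$\kappa$, say $\{\kappa b_y\colon y\in Y\}$ with
$b_y\in\bB_y\smallsetminus\{1\}$. Put
\begin{align*}
Z&=\{\gamma\in\Gamma\colon\rho_X(\gamma)\in A\text{ and }\rho_Y(\gamma)=\kappa\}\,,\\
Z'&=\{\gamma\in Z\colon\gamma b_y\in S\text{ for all }y\in Y\}\,.
\end{align*}
The set~$Z$ consists of one element from each left vertex, and so $|Z'|\ge\eps'|Z|$.

On the other hand, $Z$ is partitioned by the cosets~$\gamma\bA$ with
$\rho_Y(\gamma)=\kappa$, and~$\rho_X$ maps each part bijectively onto~$A$. One of these
parts contains at least~$\eps'|A|$ elements of~$Z'$. By the choice of~$A$ there are an
element~$c$ of the corresponding coset and elements $a_x\in\bA_x\smallsetminus\{1\}$ such
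that $ca_x\in Z'$ for all $x\in X$. Thus
\begin{equation}\label{eq:grid}
ca_xb_y\in S\qquad\text{for all $x\in X$ and $y\in Y$.}
\end{equation}

Since $\rho_X(ca_x)\in A$ and $\rho_Y(cb_y)=\kappa b_y\in B$, the cosets $ca_x\bB$ and
$cb_y\bA$ are vertices of~$G$. They are distinct, because the elements~$a_x$ are distinct,
and so are the elements~$b_y$. If~$xy$ is an edge of~$F$, then $ca_xb_y=cb_ya_x$ is an edge
joining $ca_x\bB$ to $cb_y\bA$, and by~\eqref{eq:grid} it belongs to~$S$.

Conversely, suppose that these two cosets intersect, say $a_x\beta=b_y\alpha$ with
$\alpha\in\bA$ and $\beta\in\bB$. Applying~$\rho_X$ and~$\rho_Y$ we obtain $\alpha=a_x$ and
$\beta=b_y$, so~$a_x$ and~$b_y$ commute in~$\Gamma$. Their commutator has length at most
$4\le g$, and hence they commute in~$\widetilde\Gamma$ as well. If~$xy$ were not an edge
of~$F$, then~$\bA_x$ and~$\bB_y$ would generate their free product in~$\widetilde\Gamma$,
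a contradiction. So the copy of~$F$ is induced.
\end{proof}

\subsection{Short cycles}\label{sec:girth}
It remains to show that the restriction to separated sets has destroyed all short cycles.

\begin{lemma}\label{lem:girth}
We have $\girth(G)\ge g$.
\end{lemma}

\begin{proof}
Assume that~$G$ has a cycle of length $2j<g$, where $j\ge2$. Its edges can be listed as
$\gamma,\gamma\beta_1,\gamma\beta_1\alpha_1,\dots$ with nontrivial $\alpha_i\in\bA$ and
$\beta_i\in\bB$ satisfying
\begin{equation}\label{eq:cycle}
\beta_1\alpha_1\beta_2\alpha_2\cdots\beta_j\alpha_j=1\,.
\end{equation}
As the product has fewer than~$g$ factors, this equation holds in~$\widetilde\Gamma$ too.
Two consecutive edges differing by~$\alpha_i$ are mapped by~$\rho_X$ to two elements of~$A$
differing by~$\alpha_i$. Since~$A$ is separated, and likewise~$B$, we conclude that
\begin{equation}\label{eq:wide}
\alpha_i\notin\bA_x\quad\text{and}\quad\beta_i\notin\bB_y
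\qquad\text{for all $i\in[j]$, $x\in X$, and $y\in Y$.}
\end{equation}

\smallskip
{\it First Case. We have $g\le6$.}
\smallskip

Then $j=2$ and $g\ge5$, so~$F$ has no cycle of length four. Applying~$\rho_X$ and~$\rho_Y$
to~\eqref{eq:cycle} we find $\alpha_2=\alpha_1^{-1}$ and $\beta_2=\beta_1^{-1}$. Hence
$\alpha_1$ and~$\beta_1$ commute in~$\widetilde\Gamma$. By~\eqref{eq:wide} each of the
vectors $\alpha_1\in\FF_{q_2}^X$ and $\beta_1\in\FF_{q_1}^Y$ has at least two nonzero
coordinates. So there are non-adjacent vertices $x\in X$ and $y\in Y$ at which they are
nonzero. Applying~$\rho_{\{x,y\}}$, we obtain nontrivial elements of~$\bA_x$ and~$\bB_y$
that commute in the free product $\bA_x*\bB_y$, which is absurd.

\smallskip
{\it Second Case. We have $g\ge7$.}
\smallskip

We describe the conjugates of~$\bA$ under~$\bB$ by a system of groups. Its letters are the
pairs $(x,\kappa\bB_{N(x)})$ with $x\in X$ and $\kappa\in\bB$, and its flats are the sets
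\[
P(\kappa,U)=\big\{(x,\kappa\bB_{N(x)})\colon x\in U\big\}
\qquad\text{with $\kappa\in\bB$ and $U\in\cU_X$.}
\]
We abbreviate $P(\kappa)=P(\kappa,X)$. For $\kappa,\kappa'\in\bB$ and $U,U'\in\cU_X$ we
have
\[
P(\kappa,U)\cap P(\kappa',U')=P(\kappa,U\cap U'\cap W)\,,\quad\text{where}\quad
W=\{x\in X\colon\kappa^{-1}\kappa'\in\bB_{N(x)}\}\,.
\]
If $\kappa=\kappa'$, then $W=X$. If $\kappa\ne\kappa'$ and~$W$ has two distinct elements,
then by~\eqref{eq:cap} these have a common neighbour~$y$, necessarily unique, and
$\kappa^{-1}\kappa'\in\bB_y$. Using~\eqref{eq:cap} again we obtain $W=N(y)$. So in all
cases $W\in\cU_X$, and the flats are closed under intersections. As~$B$ is separated, the
argument also shows $|P(\kappa)\cap P(\kappa')|\le1$ for distinct $\kappa,\kappa'\in B$. In
particular, distinct elements of~$B$ have distinct flats.

To the flat $P(\kappa,U)$ we assign a copy of the group~$\bA_U$, with the inclusions
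inherited from~$\bA$. Let~$\Lambda$ be the colimit of this system. The inclusions
$\bA_U\le\bA$ define a homomorphism $\Lambda\lra\bA$, so all groups of the system embed
into~$\Lambda$. The flats contained in $P(\kappa,U)$ are exactly the sets $P(\kappa,U')$
with $U'\in\cU_X$ and $U'\subseteq U$. Hence the system inherits
Definition~\ref{dfn:loose}\ref{it:loose} from $(\bA_U)_{U\in\cU_X}$ and is $2g$-loose.

\begin{clm}\label{clm:ports}
The incidence graph of $\{P(\kappa)\colon\kappa\in B\}$ has no cycle of length less
than~$g$.
\end{clm}

\begin{proof}
Such a cycle would consist of flats $P(\lambda_1),\dots,P(\lambda_m)$ with distinct
$\lambda_i\in B$ and $2\le m<g/2$, together with distinct letters, one from each set
$P(\lambda_i)\cap P(\lambda_{i+1})$, where indices are read modulo~$m$. Let~$x_i$ be the
first coordinate of the $i$-th letter. The elements $u_i=\lambda_i^{-1}\lambda_{i+1}$
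satisfy $u_i\in\bB_{N(x_i)}$ and $u_1\cdots u_m=1$. Since~$B$ is separated, none of them
lies in a group~$\bB_y$. In particular, $|N(x_i)|\ge2$.

Distinct letters of a flat have distinct first coordinates, so $x_i\ne x_{i+1}$. As~$F$ has
no cycle of length four, it follows that $N(x_i)\ne N(x_{i+1})$. The incidence graph of
$\{N(x_1),\dots,N(x_m)\}$ is isomorphic to a subgraph of~$F$ with at most~$m$ vertices
in~$X$. Owing to $2m<g\le\girth(F)$ it is a forest. This contradicts
Proposition~\ref{prop:forest} applied to the $2g$-loose system $(\bB_U)_{U\in\cU_Y}$, whose
colimit is~$\bB$.
\end{proof}

For $\alpha\in\bA$ and $\kappa\in\bB$ let $\alpha^{(\kappa)}\in\Lambda$ be the copy
of~$\alpha$ in the group assigned to~$P(\kappa)$. By left multiplication~$\bB$ permutes the
letters and the flats, preserving first coordinates. It therefore acts on~$\Lambda$, and in
the semidirect product $\Lambda\rtimes\bB$ we have
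$\beta\alpha^{(\kappa)}\beta^{-1}=\alpha^{(\beta\kappa)}$. If~$xy$ is an edge of~$F$ and
$b\in\bB_y$, then the letter $(x,\bB_{N(x)})$ lies in both~$P(1)$ and~$P(b)$. So for every
$a\in\bA_x$ we have $a^{(b)}=a^{(1)}$, which means that~$a^{(1)}$ commutes with~$b$.
Consequently, the assignments $\alpha\longmapsto\alpha^{(1)}$ and $\beta\longmapsto\beta$
define a homomorphism $\widetilde\Gamma\lra\Lambda\rtimes\bB$.

Set $\kappa_0=\rho_Y(\gamma)$ and $\kappa_i=\kappa_0\beta_1\cdots\beta_i$ for $i\in[j]$.
These elements are images of edges under~$\rho_Y$, so they belong to~$B$. Moreover,
$\kappa_j=\kappa_0$ and $\kappa_i\ne\kappa_{i+1}$ for $i<j$. Mapping~\eqref{eq:cycle} to
$\Lambda\rtimes\bB$ and conjugating by~$\kappa_0$, we arrive at the relation
\[
\alpha_1^{(\kappa_1)}\alpha_2^{(\kappa_2)}\cdots\alpha_j^{(\kappa_j)}=1
\]
in~$\Lambda$. Consecutive flats among $P(\kappa_1),\dots,P(\kappa_j)$ are distinct. A cycle
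in their incidence graph would have length at most $2j<g$, so by Claim~\ref{clm:ports} this
graph is a forest. Now Proposition~\ref{prop:forest} shows that some~$\alpha_i$ lies in a
group~$\bA_x$, contrary to~\eqref{eq:wide}.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let~$G$ be the graph defined in~\S\ref{sec:graph}. As $C_0$, $d$, and~$d'$ depend only
on~$F$ and~$g$, and $\eps\le1/2$, the estimates~\eqref{eq:size} imply
property~\ref{it:size}. Properties~\ref{it:dense} and~\ref{it:girth} are
Lemmas~\ref{lem:density} and~\ref{lem:girth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let~$F$ be bipartite and apply Theorem~\ref{thm:main} with $g=\girth(F)$ and $\eps=1/r$. In
every $r$-colouring of the edges of the resulting graph~$G$, a largest colour class
contains an induced copy of~$F$. In particular~$G$ contains~$F$, so its girth is
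exactly~$g$. This shows $R^\star(F;r)\le r^C$.

For the lower bound, recall that an $r$-degenerate graph is a union of~$r$ forests. As~$F$
contains a cycle, every graph~$G$ with $G\lra(F)_r$ therefore has a subgraph of minimum
degree at least~$r+1$. If~$G$ has girth~$g$, then this subgraph has at least~$r^{g/2-1}$
vertices at distance $g/2-1$ from any given vertex.

Finally, every graph on at most~$2^r$ vertices is a union of~$r$ bipartite graphs. So
if~$F$ is not bipartite, then $R^\star(F;r)>2^r$.
\end{proof}

\end{document}
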